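\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\CV{{\mathcal V}}
\def\CA{{\mathcal A}}
\def\fD{{\mathfrak D}}
\def\sd{{\mathsf d}}
\def\d{\mathrm{d}}
\def\la{\langle}
\def\ra{\rangle}
\def\ve{\varepsilon}
\def\wh{\widehat}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Spectral operators, highly localized kernels and symmetric cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{33C50, 42C05, 42C40, 17C20, 52A20}
\keywords{Orthogonal polynomials, spectral operator, Krall--Sheffer problem, localized kernel, Jordan algebra, convex body}

\begin{abstract}
We determine, in every dimension, all positive measures whose spaces of orthogonal polynomials are eigenspaces of a second order differential operator. The measures may be singular. Those with compact support are exactly the normalized Wishart measures of Euclidean Jordan algebras; the classical weights on the sphere, ball, simplex and cone are the first examples. We prove, without an addition formula, that all the resulting convex domains have highly localized kernels. We then show that localization is itself rigid. Whatever the weight and the distance, a polytope with highly localized kernels is a simplex, and a $C^{1,1}$ or centrally symmetric convex body with such kernels is an ellipsoid.
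\end{abstract}

\maketitle

\section{Introduction}

The theory of best approximation and polynomial frames in \cite{X21,X21b} applies to a domain once its orthogonal polynomials are known to have a spectral operator and highly localized kernels. These two properties have been verified, one domain at a time, for a short list of examples. This paper asks what the complete list is.

\subsection{Motivation}
Let $\mu$ be a probability measure on $\RR^d$ with finite moments. We always assume that its support $\Omega$ is infinite and lies in no hyperplane; it may be a solid domain or a surface. Let $\Pi_n$ be the space of polynomials of degree at most $n$, regarded as a subspace of $L^2(\mu)$. Let $\CV_n=\Pi_n\ominus\Pi_{n-1}$, with reproducing kernel $P_n(x,y)$. A \emph{spectral operator} of $\mu$ is a differential operator
\[
 \fD=\sum_{i,j}a_{ij}(x)\partial_i\partial_j+\sum_i b_i(x)\partial_i,\qquad a_{ij}=a_{ji},
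\]
with real coefficients, such that
\begin{equation}\label{eq:spec}
 \fD p=-\lambda_n p\quad\mu\text{-a.e.}\quad\text{for every polynomial $p$ that represents an element of }\CV_n,
\end{equation}
where the numbers $\lambda_n$ are not all zero. The second property is the fast decay, away from the diagonal, of the kernels
\begin{equation}\label{eq:Ln}
 L_n(x,y)=\sum_{j=0}^\infty \wh a\Big(\frac jn\Big)P_j(x,y),
\end{equation}
where $\wh a$ is a smooth cut-off function.

Spectral operators were classified by Bochner \cite{B} for $d=1$ and by Krall and Sheffer \cite{KS} for $d=2$. A wider class of planar diffusion operators was classified in \cite{BOZ}. In higher dimensions there are the classical examples \cite{DX}, the cone and the conic surface \cite{X20}, and matrix models such as those of \cite{Li}, but to our knowledge there is no classification.

The kernels \eqref{eq:Ln} are known to be highly localized on the sphere \cite{NPW}, the interval, ball and simplex \cite{IPX,PX}, and the cone \cite{X21}. These proofs start from an addition formula, and the search for such formulas continues \cite{X26}. Localization fails for certain product weights on the square \cite{IPX}. On double cones and hyperboloids, both properties are obtained in \cite{X21b} only for polynomials that are even in the last variable. It is natural to ask whether the list is short because explicit formulas are scarce, or because the properties themselves are rare.

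\subsection{Main results}
The answer is given in terms of Euclidean Jordan algebras. For such an algebra $J$, the \emph{state space} $\Omega_J$ is the set of nonnegative elements of trace one. It is a base of a symmetric cone. Simplices, balls, cones over balls and sets of density matrices are examples.

Our first result, Theorem \ref{thm:class}, solves the Krall--Sheffer problem for positive measures in all dimensions. \emph{A measure has a spectral operator if and only if, up to an affine map, it is the law of $(G,W)$ or of $W/\tr W$, where $W$ is a Wishart vector in a Euclidean Jordan algebra and $G$ is an independent Gaussian vector.} No regularity is assumed of the measure or its support. In particular, no measure on a double cone or hyperboloid has a spectral operator, so a restriction such as the one in \cite{X21b} cannot be avoided. The same list contains all compactly supported measures whose polynomial heat kernel has a Gaussian bound.

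The second result, Theorem \ref{thm:loc}, shows that \emph{every state space has highly localized kernels}, for instance for the Lebesgue measure.

The third result goes in the opposite direction and assumes no differential operator. \emph{If a convex body has highly localized kernels for some weight function and some distance, then the dual of its Baran norm is infinitely differentiable, with estimates that are uniform up to the boundary} (Theorem \ref{thm:smooth}). We deduce that \emph{such a body is a simplex if it is a polytope, and an ellipsoid if it is $C^{1,1}$ or centrally symmetric} (Theorems \ref{thm:poly} and \ref{thm:ell}). Thus in these three classes the known examples are the only ones. We expect that every convex body with highly localized kernels is a state space, but we do not prove this outside the three classes.

Several ideas come from elsewhere. Jordan algebras were extracted from cumulants by Casalis \cite{C}, in her characterization of Wishart families by their variance function, and from quadratic invariants by Mendes and Radeschi \cite{MR}. Localization by finite speed of propagation goes back to \cite{CGT}; see also \cite{CKP}. The description of the Baran norm by inscribed ellipses is from \cite{BLMR}. Proposition \ref{prop:limit} is close to a result of Huang \cite{H}, who found the local limit of the reproducing kernel on centrally symmetric bodies for continuous positive weights.

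\subsection{Organization and convention}
Section 2 collects the background. The three results are proved in Sections 3, 4 and 5, in this order. We write $|x|$ for the Euclidean norm, $\|\cdot\|_\infty$ for the uniform norm on $\Omega$, and $\bar u=\int u\,\d\mu$. The integral operator with kernel \eqref{eq:Ln} is also denoted by $L_n$. Positive constants $c,c',c_k,\dots$ may change from line to line.

\section{Preliminaries}

We recall the definition of a localizable space, two polynomial estimates on convex bodies, and the facts on Jordan algebras that are used below.

\subsection{Localizable spaces}
Let $\sd$ be a distance on $\Omega$, with balls $B(x,r)$. Assume that $\mu$ is doubling, that is, $\mu(B(x,2r))\le c\,\mu(B(x,r))$. Put $\mu_n(x)=\mu(B(x,1/n))$ and
\[
 M_\kappa(x,y)=\mu_n(x)^{-1/2}\mu_n(y)^{-1/2}\big(1+n\sd(x,y)\big)^{-\kappa}.
\]
Doubling gives $\mu_n(x)\le c(1+n\sd(x,y))^Q\mu_n(y)$ for some $Q$. A nonnegative $\wh a\in C^\infty[0,\infty)$ supported in $[0,2]$ is \emph{admissible} if it equals $1$ on $[0,1]$ (type (a)) or vanishes on $[0,\frac12]$ (type (b)). Following \cite{X21,X21b}, we call $(\Omega,\mu,\sd)$ \emph{localizable}, and its kernels \emph{highly localized}, if for every admissible $\wh a$ and every $\kappa>0$,
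\begin{align}
 |L_n(x,y)|&\le c_\kappa M_\kappa(x,y),\label{eq:A1}\\
 |L_n(x',y)-L_n(x,y)|&\le c_\kappa\, n\sd(x,x')M_\kappa(x,y),\qquad \sd(x,x')\le\delta_0/n,\label{eq:A2}
\end{align}
where $\delta_0>0$ is fixed. These are Assertions 1 and 2 of those papers. Assertion 3 is equivalent to
\begin{equation}\label{eq:A3}
 \int_\Omega M_\kappa(x,y)\,\d\mu(y)\le c\qquad\text{for large }\kappa,
\end{equation}
which follows from doubling by summing over dyadic annuli.

\subsection{The Dubiner distance}
Let $\Omega$ be a convex body and let $\CA_+$ be the cone of affine functions that are nonnegative on $\Omega$. Define
\[
 \sd_\Omega(x,y)=\max\Big\{\big|\sqrt{u(x)}-\sqrt{u(y)}\big|:\ u\in\CA_+,\ \|u\|_\infty\le1\Big\}.
\]
Clearly $|x-y|\le c\,\sd_\Omega(x,y)$. This distance is equivalent to the one used by Dai and Prymak, who proved the following \cite[Section 2]{DP}. First,
\begin{equation}\label{eq:Bern}
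 |p(x)-p(y)|\le c\,n\,\sd_\Omega(x,y)\|p\|_\infty,\qquad p\in\Pi_n .
\end{equation}
Second, for each $x\in\Omega$ and $n\ge1$ there is $T_x\in\Pi_n$ with
\begin{equation}\label{eq:fast}
 T_x(x)=1,\qquad 0\le T_x(y)\le c\exp\big(-c'\sqrt{n\sd_\Omega(x,y)}\big),\quad y\in\Omega .
\end{equation}

\subsection{Jordan algebras and Wishart measures}
The facts in this subsection are in \cite[Chapters III, V and VII]{FK}. A Euclidean Jordan algebra $J$ is a finite dimensional commutative real algebra with identity $e$ that has two properties: the multiplications $\Lambda_uv=u\circ v$ satisfy $[\Lambda_u,\Lambda_{u\circ u}]=0$, and there is an inner product for which all $\Lambda_u$ are self-adjoint. It is an orthogonal sum of simple ideals $J_i$. The simple algebras are $\RR$, the spin factors $\RR\oplus\RR^m$, the Hermitian matrices over the reals, complex numbers or quaternions, and the $3\times3$ Hermitian matrices over the octonions.

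If $J_i$ has rank $r_i$, define $k_i$ by $\dim J_i=r_i+k_ir_i(r_i-1)/2$. Each element of $J_i$ has $r_i$ real eigenvalues, and so a trace and a determinant. On $J_i$, any inner product as above is a positive multiple of $\tr(u\circ v)$. We write $x\ge0$ if all eigenvalues of $x$ are nonnegative. These elements form a cone that is self-dual for the trace form, and the determinants are increasing on it. We put
\[
 \Omega_J=\{x\in J:\ x\ge0,\ \tr x=1\}
\]
and identify $u\in J$ with the function $x\mapsto\tr(u\circ x)$.

Let $\nu_i>0$. By Gindikin's theorem, there is a random vector $W_i$ in $J_i$ with
\[
 \EE\exp\big(\tr(\theta\circ W_i)\big)=\det(e_i-\theta)^{-\nu_i}\quad\text{for small }\theta\in J_i
\]
if and only if
\begin{equation}\label{eq:Wallach}
 \nu_i\in\big\{jk_i/2:\ 1\le j\le r_i-1\big\}\cup\big((r_i-1)k_i/2,\ \infty\big).
\end{equation}
Its law is $e^{-\tr x}$ times a measure on the cone that is homogeneous of degree $r_i\nu_i$. In the continuous range of \eqref{eq:Wallach} that measure is $c\det(x)^{\alpha_i}\d x$, where $\alpha_i=\nu_i-\dim J_i/r_i>-1$. For $\nu_i=jk_i/2$ in the discrete range, its support consists of the $x\ge0$ of rank at most $j$.

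A \emph{Wishart vector} $W$ in $J$ has independent components $W_i$ of this kind. Put $\lambda=\sum r_i\nu_i$. By homogeneity, $\tr W$ has the gamma law with parameter $\lambda$ and is independent of $W/\tr W$.

\begin{defn}
A \emph{Jacobi measure} is the law of $W/\tr W$ on $\Omega_J$. A \emph{Hermite--Laguerre measure} is the law of $(G,W)$, where $G$ is a standard Gaussian vector independent of $W$; either factor may be absent.
\end{defn}

The algebra $\RR^{d+1}$ gives the Jacobi weights on the simplex. The spin factor $\RR\oplus\RR^d$ gives $(1-|x|^2)^\alpha$ on the ball and, at the discrete parameter, the surface measure on the sphere. Adding a summand $\RR$ to it gives the weights $(t^2-|x|^2)^\alpha(1-t)^\gamma$ on the solid cone and $t^{-1}(1-t)^\gamma$ on the conic surface.

\section{Measures with a spectral operator}

We first reduce \eqref{eq:spec} to an integration by parts formula. We then show that this formula forces the Jordan identity, and deduce the classification.

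\subsection{Integration by parts}
Given a symmetric matrix $a=(a_{ij}(x))$, put $\Gamma(f,g)=\sum a_{ij}\partial_if\,\partial_jg$.

\begin{lem}\label{lem:parts}
Let $\fD$ be a spectral operator of $\mu$. After multiplying $\fD$ by a nonzero constant and changing its coefficients on a null set, there are $\lambda>0$ and $\ve\in\{0,1\}$ such that, for all affine $u,v$ and all polynomials $f$,
\begin{equation}\label{eq:parts}
 \Gamma(u,v)+\ve uv\ \text{ is affine},\qquad \int\Gamma(u,f)\,\d\mu=\lambda\int(u-\bar u)f\,\d\mu .
\end{equation}
Moreover, $\int e^{c|x|}\d\mu<\infty$ for some $c>0$, and $\Omega$ is compact if $\ve=1$.

Conversely, if \eqref{eq:parts} holds, then $\sum a_{ij}\partial_i\partial_j-\lambda\sum(x_i-\bar x_i)\partial_i$ is a spectral operator, with $\lambda_n=\ve n(n-1)+\lambda n$.
\end{lem}

\begin{proof}
By \eqref{eq:spec}, $\fD$ is symmetric on polynomials and $(\fD+\lambda_n)\Pi_n\subset\Pi_{n-1}$. In particular $\fD u=-\lambda(u-\bar u)$ with $\lambda=\lambda_1$. Since $2\Gamma(f,g)=\fD(fg)-f\fD g-g\fD f$, we have
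\[
 \int\Gamma(f,g)\,\d\mu=-\int f\,\fD g\,\d\mu,
\]
which gives the integral identity. The same formula for $\Gamma$ shows that $\Gamma(u,v)+\ve uv$ agrees a.e.\ with an affine function, where $\ve=\lambda_2/2-\lambda$. That function is unique because $\Omega$ lies in no hyperplane. So we may take $a=A(x)-\ve xx^T$ with $A$ affine.

As $\Omega$ is infinite, no $\CV_n$ is trivial. Comparing leading terms gives $\lambda_n=\ve n(n-1)+\lambda n$. We may therefore normalize so that $\ve=1$, or $\ve=0$ and $\lambda=1$.

Take $u=x_i$ and $f=x_i|x|^{2k}$ in \eqref{eq:parts} and sum over $i$. This gives
\[
 \big(\lambda+\ve(2k+1)\big)\int|x|^{2k+2}\d\mu\le c(2k+1)\int\big(|x|^{2k}+|x|^{2k+1}\big)\d\mu .
\]
By H\"older's inequality, the $L^{2k+2}(\mu)$ norm of $|x|$ is $O(1)$ if $\ve=1$ and $O(k)$ if $\ve=0$. This proves the two claims on the size of $\mu$.

It remains to see that $\lambda>0$ when $\ve=1$. The $\lambda_n$ are bounded below, so $\int\Gamma(f,f)\,\d\mu\ge-c\int f^2\d\mu$. Since $\Omega$ is compact, this extends to all smooth $f$. Add the inequalities for $f=g\cos tu$ and $f=g\sin tu$, and let $t\to\infty$. We get $\int g^2\Gamma(u,u)\,\d\mu\ge0$ for all smooth $g$, so $\Gamma(u,u)\ge0$ a.e. Hence $\lambda\int(u-\bar u)^2\d\mu=\int\Gamma(u,u)\,\d\mu\ge0$. If $\lambda=0$, all coefficients of $\fD$ vanish a.e., which is excluded.

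For the converse, apply \eqref{eq:parts} with $u=x_i$ and $f=q\,\partial_ip$, and sum over $i$. This gives $\int q\,\fD p\,\d\mu=-\int\Gamma(p,q)\,\d\mu$. So $\fD$ is symmetric, and in particular it maps polynomials that vanish a.e.\ to polynomials that vanish a.e. If $p\in\CV_n$, then $(\fD+\lambda_n)p$ belongs to $\Pi_{n-1}$ and is orthogonal to $\Pi_{n-1}$, so it is zero.
\end{proof}

\subsection{The Jordan product}
The following proposition is the case $\ve=0$. The case $\ve=1$ will be reduced to it.

\begin{prop}\label{prop:Jordan}
Let $X$ be a random vector with mean zero, nonsingular covariance and an exponential moment. Suppose that $\Gamma$ has affine coefficients and that $\EE[uf]=\EE\,\Gamma(u,f)$ for all linear $u$ and all polynomials $f$. Then, after a linear change of variables, $X$ has the law of $(G,W-\EE W)$.
\end{prop}

\begin{proof}
Let $E$ be the space of linear functions, with inner product $\la u,v\ra=\EE[uv]$. Taking $f=v$ shows that
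\begin{equation}\label{eq:prod}
 \Gamma(u,v)=\la u,v\ra+u\circ v,\qquad u\circ v\in E .
\end{equation}
This defines a commutative product on $E$. Taking $f=vw$ gives
\[
 \EE[uvw]=\la u\circ v,w\ra+\la u\circ w,v\ra .
\]
The left side is symmetric in $u,v,w$. Comparing the three such identities shows that $\la u\circ v,w\ra=\la v,u\circ w\ra$. So every $\Lambda_u$ is self-adjoint.

Let $\kappa(\theta)=\log\EE e^{\theta}$ for small $\theta\in E$. The hypothesis extends to $f=e^\theta$ by summing the series, and gives
\[
 \la\nabla\kappa,u\ra=\la\theta,u\ra+\la\nabla\kappa,\theta\circ u\ra .
\]
Put $\theta^{[1]}=\theta$ and $\theta^{[k+1]}=\theta\circ\theta^{[k]}$. Then
\begin{equation}\label{eq:kappa}
 \nabla\kappa(\theta)=(I-\Lambda_\theta)^{-1}\theta=\sum_{k\ge1}\theta^{[k]},\qquad \kappa(\theta)=\sum_{k\ge1}\frac{\la\theta,\theta^{[k]}\ra}{k+1},
\end{equation}
where the second formula follows from the first by Euler's identity.

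The term of degree five in $\kappa$ is $\frac15\la\theta^{[2]},\theta\circ\theta^{[2]}\ra$. Its gradient is $\frac15(4\theta^{[4]}+\theta^{[2]}\circ\theta^{[2]})$, and by \eqref{eq:kappa} this equals $\theta^{[4]}$. Hence $\theta^{[2]}\circ\theta^{[2]}=\theta^{[4]}$. Differentiating this identity in $\theta$ gives
\begin{equation}\label{eq:lin}
 4\Lambda_{\theta^{[2]}}\Lambda_\theta=\Lambda_{\theta^{[3]}}+\Lambda_\theta\Lambda_{\theta^{[2]}}+2\Lambda_\theta^3 .
\end{equation}
Subtracting the adjoint of \eqref{eq:lin} leaves $5[\Lambda_{\theta^{[2]}},\Lambda_\theta]=0$. This is the Jordan identity.

Let $E_0=\{u:\Lambda_u=0\}$ and $J=E_0^\perp$. Then $J$ contains all products, so it is an ideal. If $v\in J$ and $v\circ v=0$, then $\Lambda_v^3=0$ by \eqref{eq:lin}, so $\Lambda_v=0$ and $v=0$. Thus $J$ has no nonzero nilpotent elements. It is therefore semisimple and has an identity \cite[Chapter IV]{S}. So $J$ is a Euclidean Jordan algebra, and
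\begin{equation}\label{eq:nu}
 \la u,v\ra=\sum_i\nu_i\tr(u_i\circ v_i),\qquad u,v\in J,
\end{equation}
for some $\nu_i>0$. Summing the series in \eqref{eq:kappa} gives
\[
 \kappa(\theta)=\tfrac12\la\theta_0,\theta_0\ra-\sum_i\nu_i\big(\log\det(e_i-\theta_i)+\tr\theta_i\big).
\]
Identify $E$ with its dual, by the inner product on $E_0$ and by the trace form on $J$. Then the components of $X$ are independent and $X_0$ is standard Gaussian. The vector $X_i+\nu_ie_i$ has Laplace transform $\det(e_i-\theta_i)^{-\nu_i}$, so $\nu_i$ satisfies \eqref{eq:Wallach} and this vector has the law of $W_i$.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm:class}
The measure $\mu$ has a spectral operator if and only if it is the image, under an invertible affine map, of one of the following.
\begin{enumerate}
\item[(i)] A Hermite--Laguerre measure. One can take $\lambda_n=n$.
\item[(ii)] A Jacobi measure on $\Omega_J$, where $\dim J=d+1$. One can take $\lambda_n=n(n+\lambda-1)$ with $\lambda=\sum r_i\nu_i$, and $\Gamma(u,v)=u\circ v-uv$.
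\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $\mu$ has a spectral operator, and apply Lemma \ref{lem:parts}. If $\ve=0$, we translate $\mu$ to have mean zero, and Proposition \ref{prop:Jordan} gives (i).

Let $\ve=1$. Identify affine functions on $\RR^d$ with linear functions on $\RR^{d+1}$, by restriction to the points $(x,1)$. Define $\widetilde\Gamma$ on $\RR^{d+1}$, with linear coefficients, by $\widetilde\Gamma(u,v)=\Gamma(u,v)+uv$. Let $X=R\cdot(x,1)$, where $x$ has law $\mu$ and $R$ is an independent gamma variable with parameter $\lambda$. If $f$ is homogeneous of degree $k$, then
\[
 \EE f(X)=(\lambda)_k\int f\,\d\mu,\qquad \widetilde\Gamma(u,f)=\Gamma(u,f)+k\,uf\quad\text{at the points }(x,1).
\]
Multiplying by $(\lambda)_k$ shows that the integral identity in \eqref{eq:parts} is equivalent to
\begin{equation}\label{eq:lift}
 \EE\,\widetilde\Gamma(u,f)=\EE\big[(u-\EE u)f\big].
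\end{equation}
So Proposition \ref{prop:Jordan} applies to $X-\EE X$. The product in \eqref{eq:prod} is $\widetilde\Gamma(u,v)$, and the constant function $1$ on $\RR^d$ is an identity $e$ for it. Hence there is no Gaussian factor. By \eqref{eq:lift} and \eqref{eq:nu},
\[
 \EE u(X)=\EE\,\widetilde\Gamma(e,u)=\la e,u\ra=\sum_i\nu_i\tr u_i=\EE u(W).
\]
Thus $X$ has the law of $W$, and $R=e(X)=\tr X$. This gives (ii).

Conversely, let $W$ be a Wishart vector and $\widetilde\Gamma(u,v)=u\circ v$. The derivative of $-\sum\nu_i\log\det(e_i-\theta_i)$ in the direction $u-\theta\circ u=(e-\theta)\circ u$ is $\sum\nu_i\tr u_i$. This is \eqref{eq:lift} for $f=e^\theta$, and hence \eqref{eq:lift} holds for all polynomials. Together with Gaussian integration by parts, it gives \eqref{eq:parts} with $\ve=0$ in case (i). In case (ii), $\tr W$ is a gamma variable independent of $W/\tr W$, so the equivalence above gives \eqref{eq:parts} with $\ve=1$. Lemma \ref{lem:parts} completes the proof.
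\end{proof}

For example, the compact supports for $d=3$ are, up to affine maps, exactly the tetrahedron, the ball, the sphere, the solid cone and the conic surface. The first simple algebra of rank three appears for $d=5$.

\begin{cor}
Let $\varrho\ge0$. No measure whose support is
\[
 \{(x,t):|x|^2\le t^2-\varrho^2\le1\}\qquad\text{or}\qquad\{(x,t):|x|^2=t^2-\varrho^2\le1\}
\]
has a spectral operator.
\end{cor}

\begin{proof}
Hermite--Laguerre measures have unbounded support. The support of a Jacobi measure contains all idempotents of rank one, so its convex hull is $\Omega_J$. It is either all of $\Omega_J$ or a subset of the boundary. The two sets above are not convex, and each contains the interior point $(0,\varrho)$ of its convex hull.
\end{proof}

\begin{cor}
Let $\Omega$ be compact. Let $\lambda_0=0$ and let $\lambda_n\ge0$ be any numbers, not all zero. Suppose that the operator $H_t$, equal to $e^{-t\lambda_n}$ on $\CV_n$, has a kernel with
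\[
 \int|H_t(x,y)|\,|x-y|^3\,\d\mu(y)=o(t),\qquad t\to0+,\quad x\in\Omega .
\]
Then $\mu$ is an affine image of a Jacobi measure.
\end{cor}

\begin{proof}
For a polynomial $f$, the limit $\fD f=\lim_{t\to0}(H_tf-f)/t$ exists and satisfies \eqref{eq:spec}. Replace $f$ by its Taylor polynomial of degree two at $x$. By hypothesis this does not change $\fD f(x)$. So $\fD$ is a second order differential operator, and Theorem \ref{thm:class} applies.
\end{proof}

The hypothesis holds, with $O(t^{3/2})$, if $H_t$ has a Gaussian upper bound in a distance $\sd\ge c|x-y|$ for which $\mu$ is doubling.

\section{Highly localized kernels on state spaces}

In this section $\Omega=\Omega_J$, $\sd=\sd_\Omega$, and $\mu$ is the Jacobi measure with density $c\prod_i\det(x_i)^{\alpha_i}$. We check the doubling property, prove that waves travel with finite speed, and then estimate the kernels.

\subsection{Doubling and finite speed}

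\begin{lem}
If all $\alpha_i\ge0$, then $\mu$ is doubling.
\end{lem}

\begin{proof}
For $s,t\ge0$ we have $\big|\sqrt{(3s+t)/4}-\sqrt s\big|\le\frac12|\sqrt t-\sqrt s|$. So the map $y\mapsto\frac34x+\frac14y$ sends $B(x,2r)$ into $B(x,r)$. Its Jacobian is $4^{-d}$, and $\det(\frac34x_i+\frac14y_i)\ge4^{-r_i}\det(y_i)$.
\end{proof}

Let $A$ be the self-adjoint operator on $L^2(\mu)$ that equals $\sqrt{\lambda_k}$ on $\CV_k$, where $\lambda_k=k(k+\lambda-1)$.

\begin{lem}\label{lem:speed}
Let $u\in\CA_+$ with $\|u\|_\infty\le1$. If $f\in L^2(\mu)$ is supported in $\{\sqrt u\le b\}$, then $\cos(tA)f$ is supported in $\{\sqrt u\le b+|t|/2\}$.
\end{lem}

\begin{proof}
The form $\Gamma$ is nonnegative, since $\Gamma(v,v)(x)$ is the value at $x$ of the Jordan square of $v-v(x)e$. By self-duality $0\le u\le e$, so $u\circ u\le u$ and $\Gamma(u,u)\le u$. Hence $\psi=\sqrt{u+\eta}$, with $\eta>0$, is smooth on $\Omega$ and $\Gamma(\psi,\psi)\le\frac14$.

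Let $\chi$ be smooth and nondecreasing, with zero set $(-\infty,b']$. For a polynomial $f$, put $F=\cos(tA)f$ and
\[
 I(t)=\int\chi(\psi-t/2)\big(F_t^2+\Gamma(F,F)\big)\,\d\mu .
\]
Using $F_{tt}=\fD F$ and integrating by parts, we get
\[
 I'(t)=-\int\chi'(\psi-t/2)\Big(\tfrac12F_t^2+\tfrac12\Gamma(F,F)+2F_t\,\Gamma(\psi,F)\Big)\d\mu\le0 .
\]
Now let $f$ be smooth and supported in $\{\psi<b'\}$, and approximate it in $C^1$ by polynomials. Along the approximation $I(0)\to0$, so $I(s)\to0$ uniformly for $s\ge0$. Integrating $F_s$ over $0\le s\le t$ shows that $\cos(tA)f=0$ on $\{\psi>b'+t/2\}$. The lemma follows by approximation in $L^2$, letting $\eta\to0$ and $b'\downarrow b$.
\end{proof}

\subsection{Estimates of the kernels}

\begin{thm}\label{thm:loc}
If $\mu$ is doubling, in particular if all $\alpha_i\ge0$, then $(\Omega_J,\mu,\sd_\Omega)$ is localizable.
\end{thm}

\begin{proof}
We may assume that $n$ is large. Let $p\in\Pi_{3n}$, and let $|pT_x|$ attain its maximum $m$ at $z$. By \eqref{eq:Bern}, $|pT_x|\ge m/2$ on $B(z,c/n)$. By \eqref{eq:fast} and doubling,
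\[
 \int p^2\,\d\mu\ge c\,m^2e^{c'\sqrt{n\sd(x,z)}}\mu\big(B(z,c/n)\big)\ge c\,p(x)^2\mu_n(x).
\]
So the reproducing kernel $K_{3n}$ of $\Pi_{3n}$ satisfies $K_{3n}(x,x)\le c/\mu_n(x)$. The function $g_x=T_xK_{3n}(x,\cdot)$ represents evaluation at $x$ on $\Pi_{2n}$. Therefore
\begin{equation}\label{eq:gx}
 L_n(x,y)=\la L_ng_x,g_y\ra,\qquad \|g_x\|_{L^2(\{\sd(x,\cdot)\ge r\})}\le c\,e^{-c'\sqrt{nr}}\mu_n(x)^{-1/2},\quad r\ge0 .
\end{equation}

Put $\beta=(\lambda-1)/2$ and $F_n(s)=\wh a\big(\sqrt{s^2+\beta^2/n^2}-\beta/n\big)$. Since $\wh a$ is constant on $[0,\frac12]$, we have $L_n=F_n(A/n)$, and the even functions $F_n$ form a bounded family in $C_c^\infty(\RR)$. Thus
\[
 L_n=\frac1{2\pi}\int_\RR\wh F_n(s)\cos(sA/n)\,\d s,\qquad|\wh F_n(s)|\le c_\kappa(1+|s|)^{-\kappa-1}.
\]

Let $\delta=\sd(x,y)$. After interchanging $x$ and $y$ if necessary, choose $u$ as in Lemma \ref{lem:speed} with $\sqrt{u(y)}-\sqrt{u(x)}=\delta$. Let $f$ and $g$ be the restrictions of $g_x$ and $g_y$ to $B(x,\delta/4)$ and $B(y,\delta/4)$. By the lemma, $\la\cos(sA/n)f,g\ra=0$ for $|s|<n\delta$. Hence $|\la L_nf,g\ra|\le c_\kappa M_\kappa(x,y)$. The remaining parts of $\la L_ng_x,g_y\ra$ obey the same bound by \eqref{eq:gx}, because $L_n$ is uniformly bounded on $L^2(\mu)$. This proves \eqref{eq:A1}.

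Finally, let $q=L_n(\cdot,y)T_x$. By \eqref{eq:A1}, \eqref{eq:fast} and doubling, $\|q\|_\infty\le c_\kappa M_\kappa(x,y)$. We have
\[
 L_n(x',y)-L_n(x,y)=q(x')-q(x)+L_n(x',y)\big(T_x(x)-T_x(x')\big).
\]
Applying \eqref{eq:Bern} to $q$ and to $T_x$ gives \eqref{eq:A2}.
\end{proof}

\section{Convex bodies with highly localized kernels}

In this section $d\ge2$, $\Omega$ is a convex body, and $\d\mu=\varpi\,\d x$ has support $\Omega$. From Subsection 5.2 on, we assume that $(\Omega,\mu,\sd)$ is localizable for some distance $\sd$. We show that $L_n$ acts locally as a Fourier multiplier whose symbol depends only on $\Omega$. Localization makes this symbol smooth, and smoothness then restricts the shape of $\Omega$.

\subsection{A norm defined by inscribed ellipses}
For an interior point $x$, let $Y_x$ be the set of $y\in\RR^d$ for which some ellipse
\[
 \gamma(s)=x\cos^2\tfrac s2+z\sin^2\tfrac s2+y\sin s,\qquad s\in\RR,
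\]
possibly degenerate, lies in $\Omega$. The ellipse lies in $\Omega$ exactly when $z\in\Omega$ and
\begin{equation}\label{eq:insc}
 (\nabla v\cdot y)^2\le v(x)v(z)\qquad\text{for all }v\in\CA_+ .
\end{equation}
The set $Y_x$ is a symmetric convex body; it is the unit ball of the Baran norm \cite{BLMR}. Put
\[
 \sigma(x,\xi)=\max_{y\in Y_x}\xi\cdot y,\qquad\Phi=\sigma^2 .
\]
A convex combination of inscribed ellipses is inscribed. So $\sigma$ is concave in $x$, and hence continuous in the interior.

\begin{lem}\label{lem:dual}
Let $u_0(z)=\xi\cdot(z-x)$. Then $\Phi(x,\xi)$ is the infimum of $\sum t_j^2u_j(x)$ over all finite families $t_j\in\RR$, $u_j\in\CA_+$ with $\sum u_j=1$ and $\sum t_ju_j=u_0$.
\end{lem}

\begin{proof}
Let $\xi\ne0$ and call the infimum $G_0$. For $y\in Y_x$ and any such family, \eqref{eq:insc} gives
\[
 \xi\cdot y\le\sum|t_j|\sqrt{u_j(x)u_j(z)}\le\Big(\sum t_j^2u_j(x)\Big)^{1/2}.
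\]
So $0<\Phi\le G_0$.

For affine functions $v,u$ with $v>0$ on $\Omega$, let $G(v,u)$ be the same infimum under the constraints $\sum u_j=v$ and $\sum t_ju_j=u$. This is a finite sublinear function on an open cone. So there are linear functionals $\alpha,\beta$ with $G(v,u)\ge2\beta(u)-\alpha(v)$, and equality at $(1,u_0)$. Since $G(1,su_0+s')=s^2G_0+s'^2$ for $s\neq0$, we get $\beta(1)=0$ and $\beta(u_0)=\alpha(1)=G_0$. Since $G(v,tv)\le t^2v(x)$ for all real $t$, we get $\alpha(v)\ge0$ and $\beta(v)^2\le v(x)\alpha(v)$ on $\CA_+$.

Hence $\alpha(v)=G_0v(z)$ for some $z\in\Omega$, and $\beta(v)=\sqrt{G_0}\,\nabla v\cdot y$ for some $y$ that satisfies \eqref{eq:insc}. This $y$ belongs to $Y_x$ and has $\xi\cdot y=\sqrt{G_0}$.
\end{proof}

\subsection{The local limit of the kernels}
Localizability is used only through the next estimate.

\begin{lem}
For every $\wh a$ of type (a) and every $\kappa\ge0$,
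\begin{equation}\label{eq:moment}
 \int_\Omega|L_n(x,y)|\big(1+n\sd_\Omega(x,y)\big)^\kappa\,\d\mu(y)\le c_\kappa,\qquad x\in\Omega .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:A1} and \eqref{eq:A3}, this holds with $\sd$ in place of $\sd_\Omega$. So it suffices to show that $\sd_\Omega\le c\,\sd$. If $p\in\Pi_n$, then $p=L_np$. Hence \eqref{eq:A2} and \eqref{eq:A3} give $|p(x)-p(x')|\le c\,n\sd(x,x')\|p\|_\infty$ for $\sd(x,x')\le\delta_0/n$, and this is trivial otherwise. Apply it to $p=T_x$, with $n$ of order $1/\sd_\Omega(x,x')$ and so large that $T_x(x')\le\frac12$.
\end{proof}

Let $x_0$ be an interior Lebesgue point of $\varpi$ with $\varpi(x_0)>0$. Such points are dense in $\Omega$. For a function $\phi$ on $\RR^d$ put $\phi_n(x)=\phi(n(x-x_0))$, and let
\[
 \la f,g\ra_n=\frac{n^d}{\varpi(x_0)}\int f\bar g\,\d\mu ,
\]
where the bar now means complex conjugation. Suppose that the $f_n$ are uniformly bounded on $\Omega$, that $f_n(x_0+v/n)\to f(v)$ for each $v$, and that $\phi$ is a Schwartz function. Since $x_0$ is a Lebesgue point,
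\begin{equation}\label{eq:Leb}
 \la f_n,\phi_n\ra_n\to\int_{\RR^d}f\bar\phi\,\d v .
\end{equation}

\begin{prop}\label{prop:limit}
For all admissible $\wh a$ and all Schwartz functions $\phi,\psi$,
\[
 \la L_n\phi_n,\psi_n\ra_n\to\frac1{(2\pi)^d}\int_{\RR^d}\wh a\big(\sigma(x_0,\xi)\big)\,\wh\phi(\xi)\overline{\wh\psi(\xi)}\,\d\xi .
\]
\end{prop}

\begin{proof}
Write $\sigma(\xi)=\sigma(x_0,\xi)$. Fix $t>0$, and let $S_n$ be the orthogonal projection onto $\Pi_{\lfloor tn\rfloor}$. We prove two statements.
\begin{enumerate}
\item[(i)] If $\wh\phi\in C_c^\infty(\{\sigma<t\})$, then $\|\phi_n-S_n\phi_n\|_n\to0$.
\item[(ii)] If $\wh\phi\in C_c^\infty(\{\sigma>t\})$, then $\|S_n\phi_n\|_n\to0$.
\end{enumerate}
Sums of such functions are dense in $L^2(\RR^d)$. So by \eqref{eq:Leb} it will follow that
\[
 \|S_n\phi_n\|_n^2\to(2\pi)^{-d}\int_{\{\sigma\le t\}}|\wh\phi|^2\,\d\xi
\]
for every Schwartz $\phi$ and every $t$. Integrating against $-\wh a'(t)\,\d t$ and polarizing then gives the proposition.

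To prove (i), choose $t'<t$ with $\wh\phi$ supported in $\{\sigma<t'\}$, and let $m=\lfloor t'n\rfloor$. Fix $\xi\ne0$ with $\sigma(\xi)<t'$. By Lemma \ref{lem:dual} there is a family $(t_j,u_j)_{j=1}^r$, with all $u_j\neq0$, for which $\tau^2=\sum t_j^2u_j(x_0)<t'^2$. Consider the unit vectors
\[
 Z(x)=\big(\sqrt{u_j(x)}\big)_j,\qquad Z_0=Z(x_0),\qquad Z_1=\tau^{-1}\big(t_j\sqrt{u_j(x_0)}\big)_j
\]
in $\RR^r$. Note that $Z_0\perp Z_1$. With $k=\lfloor\tau n\rfloor$ and $l=\lfloor\sqrt n\rfloor$, put
\[
 Q(Z)=\big((Z_0+iZ_1)\cdot Z\big)^{2k}(Z_0\cdot Z)^{2l},\qquad q_n(x)=\frac12\sum_{\epsilon\in\{\pm1\}^r}Q(\epsilon Z(x)),
\]
where $\epsilon$ acts coordinatewise. The sum is even in each coordinate of $Z$, so $q_n$ is a polynomial in $x$ of degree at most $k+l$. Thus $q_n\in\Pi_m$ for large $n$, and $\|q_n\|_\infty\le2^{r-1}$. At $x=x_0+v/n$ we have
\[
 Z_0\cdot Z(x)=1+O(n^{-2}),\qquad Z_1\cdot Z(x)=\frac{\xi\cdot v}{2\tau n}+O(n^{-2}).
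\]
Also $|Z_0\cdot\epsilon Z_0|<1$ unless all signs in $\epsilon$ are equal. Hence $q_n(x_0+v/n)\to e^{i\xi\cdot v}$ locally uniformly.

Take a cut-off of type (a) with values in $[0,1]$ and support in $[0,t/t']$, so that $L_m\le S_n$. Since $L_mq_n=q_n$, estimate \eqref{eq:moment} shows that $L_m[e^{in\xi\cdot(x-x_0)}]$ is uniformly bounded and that its value at $x_0+v/n$ tends to $e^{i\xi\cdot v}$. Integrating against $\wh\phi$ gives $L_m\phi_n(x_0+v/n)\to\phi(v)$. By \eqref{eq:Leb}, $\la L_m\phi_n,\phi_n\ra_n$ and $\|\phi_n\|_n^2$ have the same limit. This proves (i).

To prove (ii), choose $t''>t$ with $\wh\phi$ supported in $\{\sigma>t''\}$, and let $m=\lceil tn\rceil$. Take a cut-off of type (a) with support so small that $q_n=L_m\phi_n$ has degree at most $t''n$ for large $n$. Now $S_n\le L_m$. By \eqref{eq:moment} the $q_n$ are uniformly bounded on $\Omega$. By Bernstein's estimate in each variable on a cube about $x_0$, the functions $q_n(x_0+z/n)$ form a normal family on $\mathbb C^d$. Let $f$ be a limit of a subsequence.

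Take $y\in Y_{x_0}$, its ellipse $\gamma$, a real vector $v$, and $0<\theta<1$. For large $n$ the ellipse $x_0+v/n+\theta(\gamma(s)-x_0)$ lies in $\Omega$. On it, $q_n$ is a bounded trigonometric polynomial of degree at most $t''n$. Evaluate it at $s=i\zeta/n$ with $\zeta$ real, and let $n\to\infty$ and then $\theta\to1$. We obtain $|f(v+i\zeta y)|\le c\,e^{t''|\zeta|}$. By the Paley--Wiener theorem, $\wh f$ is supported in $\{|\xi\cdot y|\le t''\}$. As $y\in Y_{x_0}$ is arbitrary, it is supported in $\{\sigma\le t''\}$. So $\int f\bar\phi=0$, and \eqref{eq:Leb} gives $\|S_n\phi_n\|_n^2\le\la q_n,\phi_n\ra_n\to0$.
\end{proof}

For an affine function $v$, let $\partial_v$ denote differentiation in the variable $\xi$ along the vector $\nabla v$.

\begin{thm}\label{thm:smooth}
For every interior point $x$, the function $\Phi(x,\cdot)$ is $C^\infty$ on $\RR^d\setminus\{0\}$. Moreover, for $v\in\CA_+$, $\xi\ne0$ and $k\ge1$,
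\begin{equation}\label{eq:smooth}
 |\partial_v^k\Phi(x,\xi)|\le c_k\big(\|v\|_\infty v(x)\big)^{k/2}\,\Phi(x,\xi)^{1-k/2},
\end{equation}
where $c_k$ does not depend on $x$, $\xi$ or $v$.
\end{thm}

\begin{proof}
We may assume that $\|v\|_\infty=1$. Fix $\wh a$ of type (a) with $\wh a'(3/2)\ne0$, and put $g(x,\xi)=\wh a(\sigma(x,\xi))$. By the definition of $\sd_\Omega$,
\[
 n|v(x)-v(y)|\le2\big(\sqrt{v(x)}+1/n\big)\big(1+n\sd_\Omega(x,y)\big)^2 .
\]
Let $x_0$ be as above and let $\phi,\psi\in C_c^\infty(\RR^d)$. By \eqref{eq:moment} and Schur's test, the operator $C_n$ with kernel $n^k(v(x)-v(y))^kL_n(x,y)$ satisfies
\[
 \limsup_{n\to\infty}|\la C_n\phi_n,\psi_n\ra_n|\le c_k\,v(x_0)^{k/2}\|\phi\|_2\|\psi\|_2 .
\]
Expand the power by the binomial theorem and apply Proposition \ref{prop:limit} to each term. The limit is the form of the $k$-fold commutator of the linear part of $v$ with the Fourier multiplier $g(x_0,\cdot)$. Up to a factor of modulus one, this commutator is the multiplier given by the distribution $\partial_v^kg(x_0,\cdot)$. Hence
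\[
 \|\partial_v^kg(x_0,\cdot)\|_{L^\infty(\RR^d)}\le c_k\,v(x_0)^{k/2}.
\]
Since the points $x_0$ are dense and $g$ is continuous, this holds at every interior point $x$.

Every direction is that of some $\nabla v$, so by polarization all derivatives of $g(x,\cdot)$ are bounded, and $g(x,\cdot)$ is smooth. Near the set $\{\sigma=3/2\}$, the function $\Phi$ is a fixed smooth function of $g$. The chain rule gives \eqref{eq:smooth} on that set, and homogeneity gives it for all $\xi\ne0$.
\end{proof}

\subsection{Polytopes}

\begin{thm}\label{thm:poly}
A convex polytope is localizable for some weight function and some distance if and only if it is a simplex.
\end{thm}

\begin{proof}
Simplices are covered by Theorem \ref{thm:loc}. Conversely, let $\Omega$ be a localizable polytope and let $\ell_k\in\CA_+$ define its facets. Fix an interior point $x$. The $\ell_k$ generate $\CA_+$, so by the Cauchy--Schwarz inequality it suffices to check \eqref{eq:insc} for them. By Farkas' lemma, $y\in Y_x$ if and only if
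\[
 Q_b(y):=\sum_kb_k\frac{(\nabla\ell_k\cdot y)^2}{\ell_k(x)}\le1\quad\text{for all } b\in D:=\Big\{b\ge0:\sum_kb_k\ell_k=1\Big\}.
\]
Only the finitely many vertices of the polytope $D$ are needed. So for some vertex $b$, the form $Q_b$ equals the squared gauge of $Y_x$ on an open cone.

Since $\sigma(x,\cdot)$ is differentiable, $Y_x$ is strictly convex, so $Q_b$ is positive definite. Hence $\Phi(x,\cdot)$ agrees with the dual quadratic form on an open set. It is also semialgebraic and $C^\infty$, and therefore analytic on $\RR^d\setminus\{0\}$ \cite[Proposition 8.1.8]{BCR}. So the two agree everywhere. That is, $Y_x=\{Q_b\le1\}$, and $Q_{b'}\le Q_b$ for all $b'\in D$.

As $b$ is a vertex, the $\ell_k$ with $b_k>0$ are linearly independent. Their gradients span $\RR^d$ and satisfy $\sum b_k\nabla\ell_k=0$. So they form a basis $\ell_0,\dots,\ell_d$ of the affine functions. Suppose that there is another facet, defined by $\ell=\sum_{k=0}^d\beta_k\ell_k$. Some coefficient is negative, say $\beta_0<0$. Give $\ell$ a small weight $\eta>0$ and replace $b_k$ by $b_k-\eta\beta_k$. This gives $b'\in D$. With $x_k=\ell_k(x)$ and $y_k=\nabla\ell_k\cdot y$,
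\[
 Q_{b'}(y)-Q_b(y)=\eta\bigg(\frac{(\sum\beta_ky_k)^2}{\sum\beta_kx_k}-\sum\frac{\beta_ky_k^2}{x_k}\bigg).
\]
The only constraint on $(y_k)$ is $\sum b_ky_k=0$. It can be dropped, because the right side is unchanged when a multiple of $(x_k)$ is added to $(y_k)$. For $(y_k)=(1,0,\dots,0)$ the right side is positive, a contradiction. So $\Omega$ has $d+1$ facets.
\end{proof}

\subsection{Smooth bodies and symmetric bodies}
Let $h(\xi)=\max_{x\in\Omega}\xi\cdot x$. Put $P(\xi)=h(\xi)h(-\xi)$, $\Delta(\xi)=h(\xi)-h(-\xi)$, and
\[
 \Psi(x,\xi)=\big(h(-\xi)+\xi\cdot x\big)\big(h(\xi)-\xi\cdot x\big)=P(\xi)+(\xi\cdot x)\Delta(\xi)-(\xi\cdot x)^2 .
\]
Apply Lemma \ref{lem:dual} to the two functions obtained by dividing the factors of $\Psi$ by their sum. This shows that $\Phi\le\Psi$.

Let $x_-$ and $x_+$ minimize and maximize $\xi\cdot x$ on $\Omega$. For $w\perp\xi$ put
\[
 \gamma_w(s)=x_-\cos^2\tfrac s2+x_+\sin^2\tfrac s2+w\sin s .
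\]
Then $(\xi\cdot\gamma_w')^2=\Psi(\gamma_w,\xi)$. Suppose that $\gamma_w$ lies in $\Omega$ and that $x=\gamma_w(s)$, with $0<s<\pi$, is an interior point. Then $\gamma_w'(s)\in Y_x$, and so
\begin{equation}\label{eq:two}
 \Phi(x,\xi)=\Psi(x,\xi),\qquad\gamma_w'(s)=\nabla_\xi\sigma(x,\xi).
\end{equation}
The next lemma applies \eqref{eq:smooth} along the largest of these ellipses.

\begin{lem}\label{lem:quad}
Let $U\subset\RR^d\setminus\{0\}$ be a connected open cone. Suppose that on $U\cup(-U)$ the function $h$ is $C^\infty$ and its Hessian has rank $d-1$. Then, after a translation of $\Omega$, we have $\Delta=0$ on $U$, and $h^2$ agrees on $U$ with a quadratic form.
\end{lem}

\begin{proof}
Fix $\xi\in U$, so that $x_\pm=\nabla h(\pm\xi)$. Scale $\xi$ so that $\xi\cdot(x_+-x_-)=1$, and put the origin at the midpoint of $x_-$ and $x_+$. Below, $\omega$ ranges over the nonzero vectors orthogonal to $x_+-x_-$. Let $H_\pm(\omega)>0$ be the second derivative of $h$ at $\pm\xi$ along $\omega$. Let $S$ be the symmetric convex set of those $w\perp\xi$ for which $\gamma_w$ lies in $\Omega$.

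\emph{Step 1: the estimate \eqref{eq:smooth} holds for $\Psi$ at $(\gamma_w(s),\xi)$ whenever $w\in S$ and $0<s<\pi$.} Put
\[
 R(\nu)=\big(h(-\nu)+\nu\cdot x_-\big)\big(h(-\nu)+\nu\cdot x_+\big).
\]
By \eqref{eq:insc}, $w\in S$ if and only if $(\omega\cdot w)^2\le R(\alpha\xi+\omega)$ for all $\omega$ and all real $\alpha$. The two factors of $R$ are nonnegative and convex. By the assumption on the Hessian, they vanish only on the rays through $\xi$ and $-\xi$, respectively. By Taylor's formula, $R(\alpha\xi+\omega)$ extends to $\alpha=\pm\infty$ with the values $\frac12H_\mp(\omega)$. The extension is positive and jointly continuous in $(\alpha,\xi,\omega)$.

Hence $S$ has nonempty interior in $\xi^\perp$, its interior is described by the strict inequalities, and these persist under small changes of $\xi$ and $w$. If $w$ is interior to $S$, then \eqref{eq:two} shows that $\Phi=\Psi$ in a neighborhood of $(\gamma_w(s),\xi)$. So \eqref{eq:smooth} holds for $\Psi$ there, and by continuity it holds for all $w\in S$.

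\emph{Step 2: the boundary of $S$.} Consider the two ellipsoids
\[
 S_\pm=\{w\perp\xi:\ 2(\omega\cdot w)^2\le H_\pm(\omega)\text{ for all }\omega\}.
\]
Both contain $S$. We claim that $\partial S\subset\partial S_-\cup\partial S_+$. If $w\in\partial S$, then $(\omega\cdot w)^2=R(\alpha\xi+\omega)$ for some $\omega$ and some $\alpha\in[-\infty,\infty]$. The claim is clear if $\alpha$ is infinite.

If $\alpha$ is finite, let $v\in\CA_+$ have gradient $\alpha\xi+\omega$ and minimum zero. Then $(\nabla v\cdot w)^2=v(x_-)v(x_+)>0$. After replacing $w$ by $-w$ if necessary, $v(\gamma_w(s))=0$ for some $0<s<\pi$. By Step 1 with $k=2$, we have $\partial_v^2\Psi=0$ at this point. On the other hand, put $\tau=\sin^2\frac s2$ and $b=(\omega\cdot w)\sin s$. Differentiating the product that defines $\Psi$ gives
\begin{align*}
 \partial_v^2\Psi&=(1-\tau)H_-(\omega)+\tau H_+(\omega)+2(\alpha\tau+b)\big(\alpha(1-\tau)-b\big)\\
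 &\ge(1-\tau)H_-(\omega)+\tau H_+(\omega)-2(\omega\cdot w)^2,
\end{align*}
where we minimized over $\alpha$ and used $\sin^2s=4\tau(1-\tau)$. So $H_\pm(\omega)=2(\omega\cdot w)^2$, and the claim follows.

Thus one of the two closed sets $\partial S_\pm$ contains a nonempty relatively open part of $\partial S$. Replacing $\xi$ by $-\xi$ if necessary, we may assume that it is $\partial S_-$. Then, for every $\omega$ in some nonempty open set, there is $w\in S$ with
\[
 \beta:=\omega\cdot w>0,\qquad H_-(\omega)=2\beta^2 .
\]

\emph{Step 3: the third derivative.} Fix such $\omega$ and $w$. Let $v_\eta\in\CA_+$ have gradient $\xi+\eta\omega$ and minimum zero. Then $\|v_\eta\|_\infty\le c$ for small $\eta$, and
\[
 v_\eta(x_-)=\beta^2\eta^2+\beta'\eta^3+O(\eta^4),\qquad v_\eta(x_+)=1+v_\eta(x_-)
\]
for some real $\beta'$. Since $w\in S$, we have $v_\eta(x_-)v_\eta(x_+)\ge\beta^2\eta^2$ for both signs of $\eta$. Hence $\beta'=0$. For small $s>0$ and $\eta=-s/(2\beta)$, it follows that
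\[
 v_\eta(\gamma_w(s))=v_\eta(x_-)+\sin^2\tfrac s2+\eta\beta\sin s=O(s^4).
\]

Write $\partial_\omega$ for differentiation in $\xi$ along $\omega$. As $\Psi$ is homogeneous of degree two, its third derivative vanishes when one of the directions is $\xi$. So $\partial_{v_\eta}^3\Psi=\eta^3\partial_\omega^3\Psi$. Also $\Psi(\gamma_w(s),\xi)=\frac14\sin^2s$. Step 1 with $k=3$ therefore gives $s^3|\partial_\omega^3\Psi|\le c\,s^6/s$. That is,
\[
 \partial_\omega^3\Psi(\gamma_w(s),\xi)=\partial_\omega^3P-\tfrac12\cos s\;\partial_\omega^3\Delta+3\beta\sin s\;\partial_\omega^2\Delta=O(s^2).
\]
Consequently $\partial_\omega^2\Delta(\xi)=0$ and $\partial_\omega^3P(\xi)=\frac12\partial_\omega^3\Delta(\xi)$. These are polynomial identities in $\omega$ that hold on an open set, so they hold for all $\omega$.

By homogeneity, the first identity says that the Hessian of $\Delta$ vanishes at $\xi$. This conclusion does not depend on the origin or on the sign of $\xi$, and it holds for every $\xi\in U$. So $\Delta$ is linear on $U$, and the midpoint $\frac12\nabla\Delta$ is the same for all $\xi\in U$. With this point as the origin, $\Delta=0$ and $P=h^2$ on $U$. The second identity and homogeneity now show that all third derivatives of $h^2$ vanish on $U$.
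\end{proof}

A convex body with $C^{1,1}$ boundary has the following property, which is all that we use: for some $\rho>0$, every boundary point lies on a ball of radius $\rho$ contained in the body.

\begin{thm}\label{thm:ell}
Let $\Omega$ be a convex body that is centrally symmetric or has $C^{1,1}$ boundary. Then $\Omega$ is localizable for some weight function and some distance if and only if it is an ellipsoid.
\end{thm}

\begin{proof}
Ellipsoids are covered by Theorem \ref{thm:loc}. Assume that $\Omega$ is localizable.

Suppose first that $\Omega=-\Omega$. Taking $x_-=-x_+$ and $w=0$ in \eqref{eq:two} gives $h^2=\Phi(0,\cdot)$, which is smooth away from $0$ by Theorem \ref{thm:smooth}. Its Hessian is positive definite at any point where $h$ attains its minimum on the unit sphere. Let $U$ be a component of the set where this Hessian is positive definite. By Lemma \ref{lem:quad}, the Hessian is constant on $U$. So $U$ is closed in $\RR^d\setminus\{0\}$, and hence is all of it. Thus $h^2$ is a quadratic form and $\Omega$ is an ellipsoid.

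Now suppose that the boundary is $C^{1,1}$. Let $|\xi|=1$ and make any choice of $x_\pm$. The balls of radius $\rho$ centered at $x_\pm\mp\rho\xi$ lie in $\Omega$, so
\begin{equation}\label{eq:ball}
 v(x_\pm)\ge\rho\big(|\nabla v|\pm\nabla v\cdot\xi\big),\qquad v\in\CA_+ .
\end{equation}
Multiplying these two inequalities and using \eqref{eq:insc}, we see that $\gamma_w$ lies in $\Omega$ whenever $w\perp\xi$ and $|w|\le\rho$. These ellipses fill a solid ellipsoid centered at the midpoint $x^*$ of $x_-$ and $x_+$.

The point $x_+$ is unique. Otherwise there is another maximizer $x_+'$ with $|x_+-x_+'|\le2\rho$. The ellipse formed with $x_-$, $x_+'$ and $w=\frac12(x_+-x_+')$ passes through $x^*$ with velocity $\frac12(x_+'-x_-)$. The curve $\gamma_0$ passes through $x^*$ with velocity $\frac12(x_+-x_-)$. This contradicts the second identity in \eqref{eq:two}. Likewise $x_-$ is unique, so $x_\pm$ depend continuously on $\xi$.

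It follows from \eqref{eq:two} that $\Phi=\Psi$ in a neighborhood of $(x^*,\xi)$. Comparing two values of $x$ and using Theorem \ref{thm:smooth}, we find that $\Delta$ and $P$ are smooth near $\xi$. Hence so is $h=\frac12(\Delta+\sqrt{\Delta^2+4P})$, because the square root is the width of $\Omega$, which is positive. By \eqref{eq:ball},
\[
 h(\nu)-\nu\cdot x_+\ge\rho\big(|\nu|-\nu\cdot\xi\big)\qquad\text{for all }\nu,
\]
so the Hessian of $h$ at $\xi$ has rank $d-1$. Lemma \ref{lem:quad} with $U=\RR^d\setminus\{0\}$ shows that $\Omega$ is an ellipsoid.
\end{proof}

\end{document}
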